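\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HL}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\bff}{\mathbf f}
\newcommand{\bu}{\mathbf u}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The bilinear Hilbert transform on homogeneous groups}
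\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Lacey and Thiele is extended, with their range of exponents, to the Heisenberg groups and to all other homogeneous groups. Oscillation along the third term of the lower central series is controlled by a trilinear smoothing inequality, and the remaining part of the operator by a time-frequency analysis that needs no band-limited functions.
\end{abstract}

\maketitle

\section{Results}

Let $G$ be a homogeneous group. That is, $G$ is a connected, simply connected nilpotent Lie group, identified with its Lie algebra $\fg=\R^n$ through the exponential map, and equipped with automorphisms $\delta_r(x)=(r^{d_1}x_1,\dots,r^{d_n}x_n)$ for $r>0$, where $d_i\ge1$. Real powers in $G$ are given by $y^a=ay$. Put $Q=\sum_i d_i$, and write $\phi^{(k)}=2^{kQ}\phi\circ\delta_{2^k}$ for functions $\phi$ on $G$. We study the operators
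\begin{equation}\label{Tdef}
T(f_1,f_2)(x)=\int_G f_1(xy^{a_1})\,f_2(xy^{a_2})\,K(y)\,dy,
\qquad K=\sum_{k\in\Z}K_k^{(k)}.
\end{equation}
Only finitely many $K_k$ are nonzero, but no bound will depend on their number. Unless otherwise indicated, the functions $f_j$ are bounded and compactly supported.

The following assumptions are in force throughout.

\smallskip
\noindent{\bf Hypothesis 1.} The real numbers $a_0=0$, $a_1$, $a_2$ are distinct.
\newline{\bf Hypothesis 2.} All $K_k$ belong to a fixed bounded subset $\mathcal K$ of $C_0^\infty(G)$.
\newline{\bf Hypothesis 3.} $\int K_k=0$ for every $k$.
\smallskip

Thus $K$ is a truncated Calder\'on--Zygmund kernel on $G$.

\begin{theorem}\label{thm:main}
Let $p_1,p_2\in(1,\infty]$ and $q^{-1}=p_1^{-1}+p_2^{-1}$, and suppose that $\tfrac23<q<\infty$. Then
\begin{equation}
\norm{T(f_1,f_2)}_{L^q(G)}\le C\norm{f_1}_{L^{p_1}(G)}\norm{f_2}_{L^{p_2}(G)},
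\end{equation}
where $C$ depends only on the homogeneous group $G$ and on $a_1,a_2,p_1,p_2,\mathcal K$.
\end{theorem}

For $G=\R$ and truncations of $K(y)=1/y$, this is the theorem of Lacey and Thiele \cite{LT1}, \cite{LT2}. Two recent preprints \cite{full1}, \cite{full2} treat the remaining exponents $\frac12<q\le\frac23$ on the line. We obtain nothing for those exponents.

The simplest noncommutative case is already new, as far as we know.

\begin{corollary}\label{cor:heis}
Let $K$ be smooth on $(\mathbb C^m\times\R)\setminus\{0\}$ and satisfy $K(rw,r^2s)=r^{-2m-2}K(w,s)$ for $r>0$. Suppose that its integral over $\{1<|w|^4+s^2<2\}$ vanishes. Then the operator defined for $f_j\in C_0^\infty$ by
\[
\mathrm{p.v.}\!\iint f_1\big(z+w,\,t+s+\tfrac12\operatorname{Im}\bar z\cdot w\big)\,
f_2\big(z-w,\,t-s-\tfrac12\operatorname{Im}\bar z\cdot w\big)\,K(w,s)\,dw\,ds
\]
is bounded from $L^{p_1}\times L^{p_2}$ to $L^q$ for the exponents of Theorem~\ref{thm:main}.
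\end{corollary}

To deduce this, decompose $K$ by a smooth partition of unity in the variable $|w|^4+s^2$ and use Fatou's lemma.

Euclidean analogues of the bilinear Hilbert transform in higher dimensions have been treated by Demeter and Thiele \cite{DT} and by Fraccaroli, Saari, and Thiele \cite{FST}. On nonabelian groups, Grafakos and Li \cite{GL} studied sums of products of linear singular integrals, which have no modulation symmetry. Ghosh and Singh \cite{GS} studied the bilinear fractional integral on the Heisenberg group, whose kernel is positive and locally integrable. Becker, van Doorn, Jamneshan, Srivastava, and Thiele \cite{BDJST} proved a Carleson theorem for doubling metric measure spaces. We have found no earlier bound for the singular operator \eqref{Tdef} on a nonabelian group.

The structure of the problem depends on the ideal
\[
\fn=[\fg,[\fg,\fg]].
\]
Let $N$ be the corresponding normal subgroup, and let $\Xi\subset\fg^*$ be the annihilator of $\fn$. For $\xi\in\Xi$ put $e_\xi(x)=e^{i\xi\cdot x}$. Let $(c_0,c_1,c_2)=(a_1-a_2,\,a_2-a_0,\,a_0-a_1)$. Since
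\begin{equation}\label{bch}
xy^a\equiv x+a\big(y+\tfrac12[x,y]\big)\pmod{\fn}
\end{equation}
and $\sum c_j=\sum c_ja_j=0$, we have
\begin{equation}\label{modulation}
\prod_{j=0}^2 e_{c_j\xi}(xy^{a_j})=1\qquad\text{for all }\xi\in\Xi.
\end{equation}
So $T$ has a modulation symmetry for each $\xi\in\Xi$, although $e_\xi$ need not be a character of $G$. In the directions of $N$, which is nontrivial exactly when $G$ has step at least three, there is instead a gain of regularity (Theorem~\ref{thm:smoothing}). The two effects are separated in \S\ref{sec:reductions}.

\section{Estimates at one scale}

Fix a homogeneous norm $\varrho$ on $G$ with $\varrho(x^{-1})=\varrho(x)$ and $\varrho(xy)\le\varrho(x)+\varrho(y)$; see \cite{HS}. Balls $B(z,r)$ refer to the metric $\dist(x,y)=\varrho(x^{-1}y)$, and $\lambda B(z,r)=B(z,\lambda r)$. Let $\HL$ be the uncentered Hardy--Littlewood maximal operator, and let $\HL_sf=(\HL|f|^s)^{1/s}$.

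\subsection{Lebesgue space bounds}

For $\omega\in C_0^\infty(G\times G)$ and $\bff=(f_0,f_1,f_2)$ set
\[
\cT_\omega(\bff)=\iint\prod_{j=0}^2f_j(xy^{a_j})\,\omega(x,y)\,dx\,dy.
\]
The substitution $x\mapsto xy^{b}$ adds $b$ to each $a_j$. Hence the normalization $a_0=0$ is immaterial, and the three indices may be permuted freely. The bounds of this section are uniform for $\omega$ in bounded subsets of $C_0^\infty$.

\begin{lemma}\label{lem:basic}
If $s_j\in[1,\infty]$ and $\sum_js_j^{-1}\le2$, then $|\cT_\omega(\bff)|\le C\prod_j\norm{f_j}_{s_j}$.
\end{lemma}

\begin{proof}
For $j\ne l$ the map $(x,y)\mapsto(xy^{a_j},xy^{a_l})$ is a diffeomorphism of $G\times G$ with constant Jacobian. This gives the bound when two exponents are $1$ and the third is $\infty$. The other cases follow by interpolation and H\"older's inequality.
\end{proof}

\subsection{Averages along $N$}

We say that a function \emph{has $D$ vanishing moments} if it annihilates all polynomials of ordinary degree at most $D$.

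\begin{lemma}\label{lem:moments}
Let $\{Y_i\}$ be a basis of the right-invariant vector fields on $G$. There is an integer $D(G)$ such that every $g\in C_0^\infty(G)$ with $D(G)$ vanishing moments can be written as $\sum_iY_ig_i$, where each $g_i\in C_0^\infty(G)$ annihilates all affine functions. The $g_i$ stay in a bounded set when $g$ does.
\end{lemma}

\begin{proof}
A test function on $\R^n$ with $D$ vanishing moments is a sum of derivatives of order $D+1$ of test functions, which can be chosen boundedly. So $g=\sum_l\partial_lh_l$, where each $h_l$ has $D-1$ vanishing moments. There are polynomials $p_{il}$ with $\partial_l=\sum_ip_{il}Y_i$. Transposing this identity gives $\partial_lh=\sum_iY_i(p_{il}h)$. Take $g_i=\sum_lp_{il}h_l$, with $D$ large.
\end{proof}

The group $N$ is itself homogeneous. Choose a basis $\{Z_\nu\}_{\nu\ge1}$ of $\fn$ with $\delta_rZ_\nu=r^{d(\nu)}Z_\nu$. We regard $Z_\nu$ as a left-invariant vector field on $G$ or on $N$, and write $\tilde Z_\nu$ for its right-invariant counterpart on $N$. For $\psi\in C_0^\infty(N)$ define
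\[
D_k^\psi f(x)=\int_Nf(x\,\delta_{2^{-k}}w)\,\psi(w)\,dw.
\]
These operators commute with left translations, and integration by parts gives
\begin{equation}\label{commute}
Z_\nu D_k^\psi=-2^{kd(\nu)}D_k^{\tilde Z_\nu\psi},\qquad
D_k^\psi Z_\nu=-2^{kd(\nu)}D_k^{Z_\nu\psi}.
\end{equation}

Fix a real $\varphi\in C_0^\infty(N)$ with $\int\varphi p=p(0)$ for all polynomials $p$ of degree at most $D(N)$. Put $P_k=D_k^\varphi$. If $N$ is trivial then $P_k$ is the identity. By Lemma~\ref{lem:moments} for $N$, and by \eqref{commute},
\begin{equation}\label{difference}
P_k-P_{k-1}=D_k^{\psi_0}=\sum_{\nu\ge1}2^{-kd(\nu)}Z_\nu D_k^{\psi_\nu}
\end{equation}
for certain $\psi_0,\psi_\nu\in C_0^\infty(N)$, all with integral zero.

\subsection{Smoothing along $N$}

Define a norm of order $-1$ in the directions of $N$ by
\[
\norm f_*=\sup\Big\{|\langle f,\phi\rangle|:\ \phi\in C_0^\infty(G),\ \norm\phi_2+\sum_\nu\norm{Z_\nu\phi}_2\le1\Big\}.
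\]

\begin{theorem}\label{thm:smoothing}
There exists $\sigma>0$ such that for all $f_j\in L^2(G)$,
\begin{equation}
|\cT_\omega(\bff)|\le C\norm{f_0}_2\norm{f_1}_2\norm{f_2}_2^{1-\sigma}\norm{f_2}_*^\sigma,
\end{equation}
and likewise for every permutation of the indices.
\end{theorem}

By \eqref{modulation}, no direction outside $\fn$ can be added to the definition of $\norm\cdot_*$. The theorem is a nilpotent relative of the mixing inequalities for three-term progressions in finite groups due to Peluse \cite{Peluse} and to Bhangale, Harsha, and Roy \cite{BHR}. Its proof is given in \S\ref{sec:smoothing}. We use it in the following form.

\begin{corollary}\label{cor:smoothing}
Let $s_j\in(1,\infty)$ satisfy $\sum_js_j^{-1}<2$. There exists $\sigma>0$ such that for all $m\ge0$,
\[
|\cT_\omega(f_0,f_1,(I-P_m)f_2)|\le C2^{-\sigma m}\prod_j\norm{f_j}_{s_j},
\]
and likewise for every permutation of the indices.
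\end{corollary}

\begin{proof}
The inequality $\norm{\phi(\,\cdot\,\exp Z)-\phi}_2\le\norm{Z\phi}_2$ and duality give $\norm{(I-P_m)f}_*\le C2^{-m}\norm f_2$. So Theorem~\ref{thm:smoothing} covers the case $s_0=s_1=s_2=2$. Interpolate with Lemma~\ref{lem:basic}.
\end{proof}

\section{Decomposition of the operator and reduction to two lemmas}\label{sec:reductions}

We may assume that every $K_k$ has $D'$ vanishing moments, where $D'$ is the product of $D(G)$ with the step of $G$. To see this, choose $\rho_\gamma\in C_0^\infty(G)$ dual to the monomials $y^\gamma$ with $|\gamma|\le D'$. Write $[\gamma]=\sum_id_i\gamma_i$ and put
\[
H_k=\sum_{0<|\gamma|\le D'}\rho_\gamma\sum_{l\ge k}2^{-(l-k)[\gamma]}\int K_l(y)\,y^\gamma\,dy,
\qquad \tilde K_k=K_k+H_{k+1}^{(1)}-H_k.
\]
The $\tilde K_k$ have $D'$ vanishing moments and lie in a bounded set determined by $\mathcal K$. For all sufficiently negative $k_0$ we have $\sum_{k\ge k_0}\tilde K_k^{(k)}=K-H_{k_0}^{(k_0)}$, and $\norm{H_{k_0}}_1\to0$ as $k_0\to-\infty$. Fatou's lemma completes the reduction.

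Define
\[
\Lambda_k(\bff)=\iint\prod_{j=0}^2f_j(xy^{a_j})\,K_k^{(k)}(y)\,dy\,dx.
\]
Split $\int f_0\,T(f_1,f_2)=\sum_k\Lambda_k(\bff)$ as $\Lambda^\flat(\bff)+\Lambda^\sharp(\bff)$, where
\[
\Lambda^\flat(\bff)=\sum_k\Lambda_k(P_kf_0,P_kf_1,P_kf_2).
\]
Let $T=T^\flat+T^\sharp$ be the corresponding splitting of the operator. For groups of step at most two, $T^\sharp=0$. The next two sections establish the following estimates.

\begin{lemma}\label{lem:sharp}
If $p_1,p_2\in(1,\infty)$ and $q>\frac23$, then
\[
\norm{T^\sharp(f_1,f_2)}_{L^{q,\infty}}\le C\norm{f_1}_{p_1}\norm{f_2}_{p_2}.
\]
\end{lemma}

\begin{lemma}\label{lem:flat}
Let $\theta_0,\theta_1,\theta_2\in(-\frac12,1)$ have sum $1$. Let $E_0,E_1,E_2$ be bounded sets of positive measure, and let $E_l$ have the largest measure. There is a set $E_l'\subset E_l$ with $|E_l'|\ge\frac12|E_l|$ such that
\begin{equation}\label{restricted}
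|\Lambda^\flat(\bff)|\le C\prod_j|E_j|^{\theta_j}
\end{equation}
whenever $|f_j|\le\one_{E_j}$ for all $j$ and $f_l$ vanishes outside $E_l'$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The passage from \eqref{restricted} to norm inequalities follows Muscalu, Tao, and Thiele \cite{MTT}. Suppose first that all $\theta_j$ are positive. Let $C^*$ be the best constant in \eqref{restricted} when no part of $E_l$ is removed. It is finite by H\"older's inequality, since only finitely many scales occur. Splitting $f_l$ according to $E_l'$ gives $C^*\le C+2^{-\min\theta_j}C^*$. So \eqref{restricted} holds without removal, with a uniform constant.

Now let $p_1,p_2<\infty$ and $(\theta_0,\theta_1,\theta_2)=(1-q^{-1},p_1^{-1},p_2^{-1})$. We claim that \eqref{restricted} holds after removal of at most half of $E_0$ alone. Only the case $\theta_0\le0$ remains, and Lemma~\ref{lem:flat} applies if $E_0$ is the largest set. If, say, $E_1$ is the largest, use the positive triple $(\eps,1-\theta_2-\eps,\theta_2)$. It gives the desired bound multiplied by $(|E_0|/|E_1|)^{\eps-\theta_0}\le1$.

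Taking $E_0=\{|T^\flat(f_1,f_2)|>\lambda\}$ shows that $T^\flat$ is of restricted weak type $(p_1,p_2,q)$. By Lemma~\ref{lem:sharp}, so is $T$. A bilinear operator that is of restricted weak type on an open set of pairs $(p_1^{-1},p_2^{-1})$, with $q^{-1}=p_1^{-1}+p_2^{-1}$, is of strong type on that set, by the multilinear Marcinkiewicz theorem \cite{GK}. Finally, the cases $p_1=\infty$ and $p_2=\infty$ follow from the case $q=1$ by duality and permutation of the indices.
\end{proof}

\section{Proof of Lemma~\ref{lem:sharp}}

We sum the single scale gain by a Littlewood--Paley decomposition relative to each scale, in the manner of \cite{CDR} and \cite{CZ}. Here the decomposition acts only along $N$.

Choose $s_j\in(1,2)$ with $\sum_js_j^{-1}<2$, with $s_1<p_1$ and $s_2<p_2$, and with $s_0<q'$ if $q>1$. This is possible because the numbers $1-q^{-1},p_1^{-1},p_2^{-1}$ have sum $1$, each is less than $1$, and any two have sum less than $\frac32$.

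Let $\Psi=\{\psi_0,\psi_\nu,\tilde Z_\nu\varphi\}$, a finite set of functions with integral zero. Define
\[
S_jf=\HL_{s_j}\big(\sup_k|P_kf|\big)+\sum_{\psi\in\Psi}\Big(\sum_k(\HL_{s_j}D_k^\psi f)^2\Big)^{1/2}.
\]
The operators $f\mapsto\sup_k|P_kf|$ and $f\mapsto(\sum_k|D_k^\psi f|^2)^{1/2}$ are bounded on $L^p(G)$ for $1<p<\infty$. This follows from the maximal and Littlewood--Paley inequalities for $N$ \cite{FoS}, applied on each coset. By the vector-valued maximal inequality on $L^{p/s_j}(\ell^{2/s_j})$ \cite{GLY}, $S_j$ is therefore bounded on $L^p(G)$ for $s_j<p<\infty$.

\begin{lemma}\label{lem:dominate}
If $\HL\one_\Omega\le\frac12$ at every point where $f_0\ne0$, then
\[
|\Lambda^\sharp(\bff)|\le C\int_{G\setminus\Omega}\prod_{j=0}^2S_jf_j.
\]
\end{lemma}

\begin{proof}
Put $\Delta_{k,0}=P_k$ and $\Delta_{k,\ell}=P_{k+\ell}-P_{k+\ell-1}$ for $\ell\ge1$. Then $\sum_\ell\Delta_{k,\ell}=I$ strongly on $L^3$. So $\Lambda^\sharp(\bff)$ is the sum, over all $k$ and all $\bl=(\ell_0,\ell_1,\ell_2)\ne0$, of
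\[
\Lambda_{k,\bl}=\Lambda_k(\Delta_{k,\ell_0}f_0,\Delta_{k,\ell_1}f_1,\Delta_{k,\ell_2}f_2).
\]
We claim that for some $\sigma>0$,
\begin{equation}\label{piece}
|\Lambda_{k,\bl}|\le C2^{-\sigma|\bl|}\sum_{(\psi^0,\psi^1,\psi^2)}\int\prod_j\Big(|B_z|^{-1}\int_{B_z}|D_{k+\ell_j}^{\psi^j}f_j|^{s_j}\Big)^{1/s_j}dz.
\end{equation}
Here $B_z=B(z,C2^{-k})$, and $z$ is restricted to those points for which $B_z$ meets $\{f_0\ne0\}$. The sum runs over triples in $\Psi\cup\{\varphi\}$ with at most one entry equal to $\varphi$.

By scaling take $k=0$. Fix $\chi\in C_0^\infty(G)$ with integral $1$. Then
\begin{equation}\label{localize}
\Lambda_0(g_0,g_1,g_2)=\int_G\cT_{\chi\otimes K_0}\big(g_0(z\,\cdot),g_1(z\,\cdot),g_2(z\,\cdot)\big)\,dz,
\end{equation}
and the integrand involves only values of the $g_j$ within a bounded distance of $z$.

Suppose that exactly one index $\ell_j$ is positive. Express $\Delta_{0,\ell_j}f_j$ by \eqref{difference}. For fixed $y$, take $x_j=xy^{a_j}$ as the variable of integration, and integrate $Z_\nu$ by parts. We have
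\[
x_j\exp(sZ_\nu)\,y^b=x_jy^b\exp\big(s\operatorname{Ad}(y^{-b})Z_\nu\big),
\]
and $\operatorname{Ad}(y^{-b})Z_\nu\in\fn$ depends polynomially on $y$. So in each resulting term, $K_0$ is multiplied by a polynomial, and one factor $P_0f_l$ is replaced by some $Z_{\nu'}P_0f_l=-D_0^{\tilde Z_{\nu'}\varphi}f_l$. Now \eqref{localize} and Lemma~\ref{lem:basic} give \eqref{piece}, with a factor $2^{-\ell_j}$.

Suppose instead that at least two indices are positive. Let $\ell_j$ be the largest, let $m=\lfloor\ell_j/2\rfloor$, and let $g=\Delta_{0,\ell_j}f_j$. Write $g=(I-P_m)g+P_mg$. For the first term use \eqref{localize} and Corollary~\ref{cor:smoothing}. By \eqref{commute} and \eqref{difference}, the second equals
\[
-\sum_\nu2^{(m-\ell_j)d(\nu)}D_m^{Z_\nu\varphi}D_{\ell_j}^{\psi_\nu}f_j,
\]
and Lemma~\ref{lem:basic} applies. This proves \eqref{piece}.

Every ball $B_z$ in \eqref{piece} satisfies $|B_z\setminus\Omega|\ge\frac12|B_z|$. So the product of averages there is at most $2|B_z|^{-1}\int_{B_z\setminus\Omega}\prod_j\HL_{s_j}D_{k+\ell_j}^{\psi^j}f_j$. Integrate in $z$. Sum in $k$ by applying the Cauchy--Schwarz inequality to two factors with $\psi^j\in\Psi$, and then sum in $\bl$.
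\end{proof}

If $q>1$, Lemma~\ref{lem:sharp} follows by taking $\Omega=\emptyset$ and using H\"older's inequality. If $q\le1$, normalize $\norm{f_1}_{p_1}=\norm{f_2}_{p_2}=1$, so that $F=S_1f_1\cdot S_2f_2$ satisfies $\norm F_q\le C$. Given a bounded set $E$ of positive measure, put
\[
\Omega=\{F>C'|E|^{-1/q}\},\qquad E'=E\cap\{\HL\one_\Omega\le\tfrac12\}.
\]
For large $C'$ we have $|E'|\ge\frac12|E|$. If $|f_0|\le\one_{E'}$, then
\[
|\Lambda^\sharp(\bff)|\le C\norm{S_0f_0}_2\norm F_{L^2(G\setminus\Omega)}\le C|E|^{1/2}|E|^{1/2-1/q}.
\]
Taking $E$ to be a superlevel set of $|T^\sharp(f_1,f_2)|$ gives the weak type inequality. \qed

\section{Proof of Lemma~\ref{lem:flat}}

The organization by tiles and trees is that of Lacey and Thiele \cite{LT1}, \cite{LT2}. Frequencies are measured in norms that depend on the ball, as in \cite{BDJST}. As in \cite{MTT2} and \cite{FST}, the estimate for a tree is obtained by replacing each function with a version localized to that tree. All of our wave packets have compact spatial support. The cancellation usually supplied by disjoint frequency supports must therefore be built into the kernels.

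\subsection{Kernels with three vanishing marginals}

For $\bu=(u_0,u_1,u_2)\in G^3$ let $\Sigma(\bu)\in\fg/\fn$ be the class of $\sum_jc_ju_j$. Let $\cV$ be the kernel of the linear map $\Sigma$. Write $z\bu=(zu_0,zu_1,zu_2)$. By \eqref{bch},
\[
\Sigma(z\bu)=\Sigma(\bu)+\tfrac12[z,\Sigma(\bu)].
\]
Thus $\bu\mapsto z\bu$ preserves measure on $G^3$ and induces a unipotent map on $\fg/\fn$. It therefore preserves $\cV$ and Lebesgue measure on $\cV$. The \emph{marginals} of a function on $\cV$ are its pushforwards under the three maps $\bu\mapsto u_j$.

\begin{lemma}\label{lem:marginals}
There exists $\kappa\in C_0^\infty(\cV)$, with all three marginals equal to zero, such that
\begin{equation}\label{represent}
\Lambda_0(P_0f_0,P_0f_1,P_0f_2)=\int_G\int_\cV\kappa(\bu)\prod_jf_j(zu_j)\,d\bu\,dz.
\end{equation}
It stays in a bounded set when $K_0$ does.
\end{lemma}

\begin{proof}
Let $\kappa^0$ be the pushforward of $\chi(x)K_0(y)\prod_j\varphi(w_j)$ under the map
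\[
(x,y,w_0,w_1,w_2)\mapsto(xy^{a_j}w_j)_{j=0,1,2}.
\]
For fixed $w_0,w_1$ this map is a diffeomorphism of $G\times G\times N$ onto $\cV$, so $\kappa^0\in C_0^\infty(\cV)$. By \eqref{localize}, $\kappa^0$ satisfies \eqref{represent}. Since $K_0$ has $D'$ vanishing moments, each marginal $g_j$ of $\kappa^0$ has $D(G)$ vanishing moments. Write $g_j=\sum_iY_ig_{j,i}$ as in Lemma~\ref{lem:moments}.

We claim that there is $\kappa^i\in C_0^\infty(\cV)$ with marginals $g_{0,i},g_{1,i},g_{2,i}$. Each $g_{j,i}$ is a sum of second derivatives $\partial_X\partial_{X'}h$ of test functions in constant directions $X,X'\in\fg$. By linearity and symmetry it suffices to realize the marginals $(\partial_X\partial_{X'}h,0,0)$. Take any test function on $\cV$ whose marginal in $u_0$ is $h$, and differentiate it in the two directions
\[
(X,\,0,\,-c_0X/c_2),\qquad(X',\,-c_0X'/c_1,\,0).
\]
Both lie in $\cV$. The first derivative annihilates the marginal in $u_1$, and the second annihilates the marginal in $u_2$. The claim follows.

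Put $\mathbf Y_i\kappa^i(\bu)=\frac d{ds}\kappa^i(\exp(sY_i)\bu)|_{s=0}$. This function has marginals $Y_ig_{j,i}$. It contributes zero to the right side of \eqref{represent}, because $dz$ is right-invariant. So $\kappa=\kappa^0-\sum_i\mathbf Y_i\kappa^i$ has the required properties.
\end{proof}

Let $\iota$ be a linear right inverse of $\Sigma$. Extend $\kappa$ to $G^3$ by $\kappa(\mathbf v+\iota(s))=\kappa(\mathbf v)b(s)$ for $\mathbf v\in\cV$, where $b\in C_0^\infty(\fg/\fn)$ and $b(0)=1$. Then for all bounded $g,h$ and each $j$,
\begin{equation}\label{cancel}
\int_{G^3}\kappa(\bu)\,h(\Sigma(\bu))\,g(u_j)\,d\bu=0.
\end{equation}

For $B=B(z,r)$ put $\pi_B(u)=z\,\delta_ru$. Rescale \eqref{represent} and apply Fourier inversion in the variable $\Sigma(\bu)$. This gives
\begin{equation}\label{model}
\Lambda^\flat(\bff)=\sum_k\int_G\int_\Xi\int_{G^3}\kappa_k(\bu)\,e^{i\zeta\cdot\Sigma(\bu)}\prod_jf_j(\pi_{B(z,2^{-k})}u_j)\,d\bu\,d\zeta\,dz,
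\end{equation}
where the $\kappa_k$ satisfy \eqref{cancel} and lie in a bounded subset of $C_0^\infty(G^3)$. After a fixed dilation of the $\kappa_k$ and a corresponding shift of $k$, we may assume that they are supported in $B(0,\frac12)^3$.

By Fourier series, each $\kappa_k$ is a rapidly convergent sum of tensor products of functions in $C_0^\infty(B(0,1))$. For a tensor product, the innermost integral in \eqref{model} is a product of three functions of $\zeta$ in $L^2\cap L^\infty(\Xi)$. This justifies the inversion.

\subsection{Tiles}

By \eqref{bch}, for each ball $B=B(z,r)$ there is a linear automorphism $\xi\mapsto\xi_B$ of $\Xi$ such that
\[
\xi\cdot\pi_B(u)=\xi\cdot z+\xi_B\cdot u.
\]
Let $M$ be a large integer, to be chosen in \S\ref{sec:summation}. Constants may depend on $M$. Let $\cA(B)$ be the set of $\phi\in C_0^\infty(B)$ with $\norm{\phi\circ\pi_B}_{C^M}\le1$.

Suppose that $B'=B(z',r')$ satisfies $r'+\dist(z,z')\le Cr$. Then $\pi_B^{-1}\pi_{B'}(u)=z''\delta_{r'/r}u$ with $z''$ bounded. All derivatives of positive order of this map are therefore $O(r'/r)$ on the unit ball. In particular,
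\begin{equation}\label{compare}
|\xi_{B'}|\le C(r'/r)|\xi_B|,\qquad\cA(B)\cdot\cA(B')\subset C\cA(B').
\end{equation}

Fix $\rho\in C_0^\infty(B(0,1))$ with integral $1$, and put $\rho_B=r^{-Q}\rho\circ\pi_B^{-1}$. For $\xi,\eta\in\Xi$ define
\begin{align*}
\alpha(f,B,\xi)&=\sup_{\phi\in\cA(B)}|B|^{-1}\Big|\int fe_\xi\phi\Big|,\\
\beta_\eta(f,B,\xi)&=\alpha\Big(f-e_{-\eta}\int fe_\eta\rho_B,\ B,\ \xi\Big).
\end{align*}

Let $k_1$ be the largest index in \eqref{model}. A \emph{tile} is a pair $\fp=(B,\xi)$ with $\xi\in\Xi$ and $B=B(z,2^{-k})$ for some integer $k\le k_1$. We write $r(B)$ for the radius of $B$. Give the set of tiles the measure $d\fp=\sum_kdz\,d\xi_B$. Since $\sum c_j=0$, \eqref{model} reads
\[
\Lambda^\flat(\bff)=\int\Lambda_\fp(\bff)\,d\fp,\qquad
\Lambda_\fp(\bff)=\int_{G^3}\kappa_k(\bu)\prod_j(f_je_{c_j\xi})(\pi_Bu_j)\,d\bu.
\]

\begin{lemma}\label{lem:tile}
For every tile $\fp=(B,\xi)$ and every $\eta\in\Xi$,
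\[
|\Lambda_\fp(\bff)|\le C\sum_j\alpha(f_j,B,c_j\xi)\prod_{l\ne j}\beta_{c_l\eta}(f_l,B,c_l\xi).
\]
\end{lemma}

\begin{proof}
The expansion of $\kappa_k$ in tensor products gives $|\Lambda_\fp(\bff)|\le C\prod_j\alpha(f_j,B,c_j\xi)$ for arbitrary $\bff$. Write $f_j=f_j'+f_j''$, where $f_j''=e_{-c_j\eta}\int f_je_{c_j\eta}\rho_B$. With $w=1+|(\xi-\eta)_B|$ we have
\[
\Big|\int f_je_{c_j\eta}\rho_B\Big|\le Cw^M\alpha(f_j,B,c_j\xi),\qquad\alpha(e_{-c_j\eta},B,c_j\xi)\le Cw^{-M}.
\]
So the coefficients $\alpha(\,\cdot\,,B,c_j\xi)$ of both $f_j'$ and $f_j''$ are at most $C\alpha(f_j,B,c_j\xi)$.

Expand $\Lambda_\fp(\bff)$ into eight terms. If two of the arguments are of the type $f''$, the integrand has the form in \eqref{cancel}, with $h(s)=e^{i(\xi-\eta)_B\cdot s}$, and the term vanishes. Each other term has at least two arguments of the type $f'$.
\end{proof}

\subsection{Selection of tops}

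\begin{lemma}\label{lem:select}
Let $\norm f_2\le1$, $\norm f_\infty\le A$, $\mu>0$, and $R\ge C(A/\mu)^{2/M}$. There is a finite family of tiles $(B_i,\xi_i)$ with $\sum_i|B_i|\le C\mu^{-2}$ that has the following property. For every tile $(B,\xi)$ with $\alpha(f,B,\xi)>\mu$ there exists $i$ such that
\begin{equation}\label{covered}
r(B)\le r(B_i),\qquad B\cap B_i\ne\emptyset,\qquad|(\xi-\xi_i)_B|\le R.
\end{equation}
\end{lemma}

\begin{proof}
A tile with $\alpha>\mu$ has $|B|\le\mu^{-2}$, so only finitely many radii occur. Choose tiles successively. At each step, take one of largest radius among the tiles with $\alpha>\mu$ that do not yet satisfy \eqref{covered} for any chosen tile. It suffices to prove the bound on $\sum|B_i|$ for each finite initial segment $I$ of this sequence. Indeed, the radii are bounded below, so the process must then stop.

Choose $\psi_i\in e_{\xi_i}\cA(B_i)$ with $\int f\psi_i>\mu|B_i|$. Let
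\[
I_j=\{i\in I:\ i\ge j,\ B_i\cap B_j\ne\emptyset\},\qquad\Gamma=\max_{j\in I}|B_j|^{-1}\sum_{i\in I_j}|B_i|.
\]
For $i\in I_j\setminus\{j\}$ we have $r(B_i)\le r(B_j)$ and $|(\xi_i-\xi_j)_{B_i}|>R$. Hence $|\langle\psi_i,\psi_j\rangle|\le CR^{-M}|B_i|$, by \eqref{compare} and integration by parts. For any $I'\subset I$ it follows that $\norm{\sum_{I'}\psi_i}_2^2\le C(1+\Gamma R^{-M})\sum_{I'}|B_i|$. Pairing with $f$ gives
\begin{equation}\label{bessel}
\mu^2\sum_{i\in I'}|B_i|\le C(1+\Gamma R^{-M})\int_{\bigcup_{I'}B_i}|f|^2.
\end{equation}
For $I'=I_j$ the union lies in $3B_j$. Therefore
\[
\Gamma\le C(A/\mu)^2(1+\Gamma R^{-M})\le\tfrac12R^M+\tfrac12\Gamma,
\]
so $\Gamma\le R^M$. Now take $I'=I$ in \eqref{bessel}.
\end{proof}

\subsection{A single tree}

The next lemma derives a square function bound from bounds on individual coefficients. It uses a smooth Calder\'on--Zygmund decomposition of the kind introduced by Fefferman and Stein \cite{FeS}. It is essential that the power of $R$ does not depend on $M$.

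\begin{lemma}\label{lem:tree}
There is a constant $C_0$ with the following property. Let $(B_0,\eta)$ be a tile and let $R\ge1$. Let $\cS$ be a measurable set of tiles $(B,\xi)$ with
\[
r(B)\le r(B_0),\qquad B\subset3B_0,\qquad|(\xi-\eta)_B|\le R.
\]
Suppose that $\alpha(f,B^*,\zeta)\le\mu$ whenever $B^*=2^mB$ for some $(B,\xi)\in\cS$ and some integer $m\ge0$, and $|(\zeta-\eta)_{B^*}|\le C_0R$. Then
\[
\int_\cS\beta_\eta(f,B,\xi)^2\,d\fp\le CR^{n+2}\mu^2|B_0|.
\]
\end{lemma}

\begin{proof}
Replacing $f$ by $fe_\eta$, we may assume that $\eta=0$. We may also assume that $\cS$ is nonempty. Let $h(x)$ be the infimum of $r+\dist(x,z)$ over the balls $B(z,r)$ of tiles in $\cS$. This function is $1$-Lipschitz and is bounded below by $2^{-k_1}$.

Choose a maximal set of points $x_i$, $i\ge1$, for which the balls $B(x_i,h(x_i)/100)$ are disjoint. Put $r_i=h(x_i)/10$ and $B_i=B(x_i,r_i)$. The balls $\frac12B_i$ cover $G$. Intersecting balls $B_i$ have comparable radii, so the $B_i$ have bounded overlap. Hence there is a nonnegative partition of unity $\chi_i\in C\cA(B_i)$ with $\int\chi_i\ge c|B_i|$.

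For each $i$, some ball $B(z,r)$ from $\cS$ satisfies $r+\dist(x_i,z)\le20r_i$. Its dyadic enlargement $B^*$ with radius in $[30r_i,60r_i)$ contains $B_i$. So the hypothesis and \eqref{compare} give
\begin{equation}\label{whitney}
\alpha(f,B_i,\zeta)\le C\mu\quad\text{whenever }|\zeta_{B_i}|\le cC_0R.
\end{equation}
In particular the means $m_i=\int f\chi_i/\int\chi_i$ are $O(\mu)$. Write
\[
f=g+\sum_i(f-m_i)\chi_i,\qquad g=\sum_im_i\chi_i,\qquad\norm g_\infty\le C\mu.
\]

Let $(B,\xi)\in\cS$ with $r(B)=r$. Then $\beta_0(f,B,\xi)$ is the supremum of $|B|^{-1}|\int f\psi|$ over the functions
\[
\psi=e_\xi\phi-\rho_B\int e_\xi\phi,\qquad\phi\in\cA(B).
\]
Such a $\psi$ is supported in $B$ and has integral zero. The derivatives of $\psi\circ\pi_B$ of each order $m\le M$ are $O(R^m)$.

Suppose that $B_i$ meets $B$. Since $h\le2r$ on $B$, we have $r_i\le r/4$ and $B_i\subset2B$. We claim that
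\begin{equation}\label{bad}
\Big|\int(f-m_i)\chi_i\psi\Big|\le CR\,\frac{r_i}r\,\mu|B_i|.
\end{equation}
If $Rr_i\le r$, replace $\psi$ by $\psi-\psi(x_i)$, which does not change the integral. By the chain rule $(\psi-\psi(x_i))\chi_i\in C(Rr_i/r)\cA(B_i)$, so \eqref{whitney} with $\zeta=0$ gives \eqref{bad}. If $Rr_i>r$, apply \eqref{whitney} with $\zeta=\xi$ and $\zeta=0$ to the two terms of $\psi$. This is allowed for large $C_0$, because $|\xi_{B_i}|\le CR$. It gives the bound $C\mu|B_i|$, which suffices.

Consequently $\beta_0(f,B,\xi)\le CR\big(\mu w(B)+\gamma(B)\big)$, where
\[
w(B)=\sum_{B_i\subset2B,\ r_i\le r}\frac{r_i|B_i|}{r|B|},\qquad
\gamma(B)=\sup_\psi|B|^{-1}\Big|\int g\one_{3B_0}\psi\Big|.
\]
The last supremum is over all $\psi\in C_0^\infty(B)$ with integral zero and $\norm{\psi\circ\pi_B}_{C^1}\le1$. We have $w\le C$. Summing and integrating over the balls that occur in $\cS$ gives
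\[
\sum_k\int w^2\,dz\le C\sum_{B_i\subset5B_0}|B_i|\sum_{2^{-k}\ge r_i}2^kr_i\le C|B_0|.
\]

The term $\gamma$ is an intrinsic square function in the sense of Wilson \cite{Wilson}, and
\[
\sum_k\int\gamma^2\,dz\le C\norm{g\one_{3B_0}}_2^2\le C\mu^2|B_0|.
\]
To verify the first inequality, linearize the supremum by a measurable choice $\psi_B$. For $r(B')\le r(B)$, the Gram kernel $|B|^{-1}|B'|^{-1}\langle\psi_B,\psi_{B'}\rangle$ is $O(|B|^{-1}r(B')/r(B))$, and it vanishes unless the balls meet. Schur's test then applies.

Integration in $\xi_B$ contributes a further factor $O(R^n)$.
\end{proof}

\subsection{Summation}\label{sec:summation}

Relabel the indices and dilate by a power of $2$, so that $|E_1|\le|E_2|\le|E_0|$ and $2^{-Q}<|E_0|\le1$. Set
\[
E_0'=E_0\setminus\bigcup_{j=0}^2\{\HL\one_{E_j}>L|E_j|\}.
\]
For a large constant $L\ge1$ we have $|E_0'|\ge\frac12|E_0|$. Put $v_j=|E_j|^{1/2}$, $v=v_1=\min_jv_j$, and $F_j=f_j/v_j$. Then $\norm{F_j}_2\le1$ and $\norm{F_j}_\infty\le v^{-1}$. We will show that for every $\eps>0$,
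\begin{equation}\label{goal}
\int|\Lambda_\fp(F_0,F_1,F_2)|\,d\fp\le C_\eps v^{1-2\eps}.
\end{equation}
This gives $|\Lambda^\flat(\bff)|\le C_\eps|E_1|^{1-\eps}|E_2|^{1/2}$. Since $\theta_1<1$ and $\theta_1+\theta_2<\frac32$, Lemma~\ref{lem:flat} follows.

Only tiles $(B,\xi)$ for which $B$ meets $E_0'$ contribute. For such a tile,
\begin{equation}\label{trivial}
\alpha(F_j,B^*,\zeta)\le Lv_j\qquad\text{for all balls }B^*\supset B\text{ and all }\zeta.
\end{equation}
For $\lambda\in2^\Z$, let $\mathcal P_\lambda$ be the set of these tiles that satisfy $\lambda<\max_j\alpha(F_j,B,c_j\xi)\le2\lambda$. It is empty unless $\lambda\le L$.

Let $J$ be a large integer and take $M=2J$. Fix $\lambda\le L$, and set
\[
R=\big(L/(v\lambda)\big)^{1/J},\qquad\mu_i=\lambda R^i\quad(0\le i\le J).
\]
Apply Lemma~\ref{lem:select} to each $F_j$ at level $\mu_i$, divide the selected frequencies by $c_j$, and take the union over $j$. We obtain families $\cF_i$ of tiles $\tau=(B_\tau,\xi_\tau)$, called tops, with
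\[
\sum_{\tau\in\cF_i}|B_\tau|\le C\mu_i^{-2}.
\]
There is a constant $C_1\ge1$ such that every tile with $\max_j\alpha(F_j,B,c_j\xi)>\mu_i$ satisfies
\begin{equation}\label{attach}
r(B)\le r(B_\tau),\qquad B\subset3B_\tau,\qquad|(\xi-\xi_\tau)_B|\le C_1R
\end{equation}
for some $\tau\in\cF_i$. We may take $\cF_J=\emptyset$, since $\mu_J\ge\norm{F_j}_\infty$.

Put $R_i=C_2^iC_1R$, where $C_2$ is a large constant. Say that a tile is \emph{attached at level $i$} to $\tau\in\cF_i$ if \eqref{attach} holds with $R_i$ in place of $C_1R$. Every tile of $\mathcal P_\lambda$ is attached at level $0$. Assign each such tile to the first top to which it is attached at the highest possible level. This partitions $\mathcal P_\lambda$ into measurable sets $\cS_{i,\tau}$, with $0\le i<J$ and $\tau\in\cF_i$.

Let $C_3=C_0\max(1,|c_0|^{-1},|c_1|^{-1},|c_2|^{-1})$. We claim that for $(B,\xi)\in\cS_{i,\tau}$ and $B^*=2^mB$ with $m\ge0$,
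\begin{equation}\label{above}
\alpha(F_j,B^*,c_j\zeta)\le\mu_{i+1}\quad\text{whenever }|(\zeta-\xi_\tau)_{B^*}|\le C_3R_i.
\end{equation}
If not, then $(B^*,\zeta)$ satisfies \eqref{attach} for some $\tau'\in\cF_{i+1}$. By \eqref{compare},
\[
|(\xi-\xi_{\tau'})_B|\le R_i+C(C_3R_i+C_1R)\le R_{i+1},
\]
provided that $C_2$ is large enough. So $(B,\xi)$ is attached at level $i+1$, contrary to its assignment.

By \eqref{trivial} and \eqref{above}, Lemma~\ref{lem:tree} applies to $F_j$, to the top $(B_\tau,c_j\xi_\tau)$, and to the tiles $(B,c_j\xi)$ with $(B,\xi)\in\cS_{i,\tau}$. Its parameters are $\max(1,|c_j|)R_i\le CR$ and $\mu=\min(\mu_{i+1},Lv_j)$. Use Lemma~\ref{lem:tile} with $\eta=\xi_\tau$, followed by the Cauchy--Schwarz inequality, to get
\begin{align*}
\int_{\cS_{i,\tau}}|\Lambda_\fp|\,d\fp
&\le CR^{n+2}|B_\tau|\sum_j\min(\lambda,v_j)\prod_{l\ne j}\min(\mu_{i+1},v_l)\\
&\le CR^{n+2}|B_\tau|\,\mu_{i+1}^2\min(\lambda,v).
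\end{align*}
The second line uses $\lambda\min(\mu_{i+1},v)\le\mu_{i+1}\min(\lambda,v)$. Summing over $\tau$ and $i$ yields
\[
\int_{\mathcal P_\lambda}|\Lambda_\fp|\,d\fp\le CR^{n+4}\min(\lambda,v)\le C(v\lambda)^{-\eps}\min(\lambda,v),\qquad\eps=\frac{n+4}J.
\]
For $\eps<1$, the sum over $\lambda$ is $O(v^{1-2\eps})$. This proves \eqref{goal}. \qed

\section{Proof of the smoothing inequality}\label{sec:smoothing}

We first show that if $\cT_\omega(\bff)$ is large, then $f_2$ correlates with many of its images under a certain nilpotent group $H$ of transformations of $G$. We then show that such a function correlates with one that is regular along the commutator subgroup of $H$. The orbits of that subgroup contain the cosets of $N$.

\subsection{A nilpotent group of transformations}

Let $t=(a_2-a_0)/(a_1-a_0)$, so that $t\ne0,1$. Let $L_x$ denote left translation by $x$. Define
\[
\Theta_0(u)=tu,\qquad\Theta_x=L_x\Theta_0L_x^{-1}.
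\]
The three points $x_j=xy^{a_j}$ are related by $x_2=\Theta_{x_0}(x_1)$.

Let $\mathcal U$ be the group of maps $u\mapsto(u_i+p_i(u))_{i\le n}$, where each $p_i$ is a linear combination of monomials $u^\gamma$ with $[\gamma]<d_i$. It acts faithfully and unipotently on the span of the monomials with $[\gamma]\le\max_id_i$. So it is a connected, simply connected nilpotent Lie group, on which the group operations and the logarithm are polynomial. Its elements preserve Lebesgue measure. It contains every $L_x$ and is normalized by $\Theta_0$, so it contains every $\Theta_{x'}\Theta_x^{-1}$.

Let $H\subset\mathcal U$ be the subgroup generated by the maps $\Theta_{x'}\Theta_x^{-1}$. It is arcwise connected, and hence is a connected Lie subgroup by Yamabe's theorem \cite{Yamabe}. Thus $H=\exp\fh$, where $\fh$ is a finite-dimensional nilpotent Lie algebra of divergence-free polynomial vector fields on $G$. Since $L_z\Theta_xL_z^{-1}=\Theta_{zx}$, left translations normalize $H$. They therefore preserve $\fh$ and $\fh'=[\fh,\fh]$.

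\begin{lemma}\label{lem:span}
Each left-invariant field $Z_\nu$ is a linear combination of elements of $\fh'$ with smooth coefficients.
\end{lemma}

\begin{proof}
For $Y\in\fg$, the Campbell--Hausdorff formula gives
\[
R_Y(u):=\tfrac d{ds}L_{sY}(u)\big|_{s=0}=Y-\tfrac12[u,Y]+\tfrac1{12}[u,[u,Y]]+O(|u|^3).
\]
The curve $\Theta_0\Theta_{sY}^{-1}=(\Theta_0L_{sY}\Theta_0^{-1})L_{sY}^{-1}$ lies in $H$, and its tangent at $s=0$ is the field $tR_Y(u/t)-R_Y(u)$. Dividing by $t-1$ gives an element of $\fh$ of the form
\[
W_Y(u)=Y-\tfrac1{12t}[u,[u,Y]]+O(|u|^3).
\]
By the Jacobi identity,
\[
[X,[u,Y]]+[u,[X,Y]]-[Y,[u,X]]-[u,[Y,X]]=3[u,[X,Y]].
\]
Hence the commutator of the vector fields $W_X$ and $W_Y$ is $-\frac1{4t}[u,[X,Y]]+O(|u|^2)$, and
\[
[W_{X'},[W_X,W_Y]](0)=-\tfrac1{4t}[X',[X,Y]].
\]
So there is $V\in\fh'$ with $V(0)=Z_\nu(0)$. The field $(L_z)_*V$ belongs to $\fh'$, depends smoothly on $z$, and agrees with $Z_\nu$ at the point $z$.
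\end{proof}

\begin{lemma}\label{lem:walk}
Let $\chi\in C_0^\infty(G)$ be a probability density. Let $\mu_m$ be the law of a product of $m$ factors $\Theta_{x'}\Theta_x^{-1}$, in which all $2m$ points are independent with density $\chi$. There exist $m$ and $c>0$ such that $\mu_m(E)\le C|E|^c$ for all Borel sets $E\subset H$, where $|E|$ is Haar measure.
\end{lemma}

\begin{proof}
The product of $m$ factors defines a polynomial map $\Phi_m:G^{2m}\to H\cong\fh$, and the images of these maps cover $H$. By Sard's theorem, for some $m$ the Jacobian matrix of $\Phi_m$ has a minor $\mathcal J$ of order $\dim H$ that is not identically zero. Since $\mathcal J$ is a polynomial, the event $|\mathcal J|<\lambda$ has probability $O(\lambda^{c'})$ for some $c'>0$.

On the complementary event, freeze the variables with respect to which the minor is not taken. By B\'ezout's theorem, each point of $H$ has boundedly many preimages at which $\mathcal J\ne0$. A change of variables therefore bounds the probability that $\Phi_m\in E$ and $|\mathcal J|\ge\lambda$ by $C\lambda^{-1}|E|$. Take $\lambda=|E|^{1/2}$.
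\end{proof}

\subsection{Reduction to matrix coefficients}

Multiplication by a fixed test function is bounded for $\norm\cdot_*$, and $\norm\cdot_*\le\norm\cdot_2$. So we may assume that $f=f_2$ is smooth, is supported in a fixed compact set, and has $\norm f_2=1$.

Define unitary operators on $L^2(G)$ by $U_xg=|t|^{n/2}g\circ\Theta_x$. For a unit vector $g$, let $\Pi_g$ be the orthogonal projection onto $\mathbb Cg$. The Hilbert--Schmidt inner product of $\Pi_g$ and $\Pi_{g'}$ is $|\langle g,g'\rangle|^2$. Choose a probability density $\chi\in C_0^\infty(G)$ that is positive on a sufficiently large ball. For Hilbert--Schmidt operators $A$ put
\[
\cE(A)=\int U_xAU_x^*\,\chi(x)\,dx,\qquad\text{and let }\gamma=\norm{\cE(\Pi_f)}_{HS}.
\]
For every unit vector $g$ we then have $\int|\langle U_xf,g\rangle|^2\chi(x)\,dx\le\gamma$. Use $(x_0,x_1)$ as coordinates in $\cT_\omega$, and separate these variables in $\omega$ by a Fourier series. The Cauchy--Schwarz inequality gives
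\begin{equation}\label{gamma}
|\cT_\omega(\bff)|\le C\gamma^{1/2}\norm{f_0}_2\norm{f_1}_2.
\end{equation}

We now iterate $\cE^*\cE$ until its measure spreads over $H$, a device used for convolution operators by Christ \cite{Christ}. We have $U_x^*U_{x'}g=g\circ\Theta_{x'}\Theta_x^{-1}$. By the spectral theorem and Jensen's inequality,
\[
\int_H|\langle f\circ h,f\rangle|^2\,d\mu_m(h)=\big\langle(\cE^*\cE)^m\Pi_f,\Pi_f\big\rangle_{HS}\ge\gamma^{2m}.
\]
The integrand is at most $1$, so it is at least $\frac12\gamma^{2m}$ on a set of $\mu_m$-measure at least $\frac12\gamma^{2m}$. Fix a probability density $\varpi\in C_0^\infty(H)$ that is positive on the support of $\mu_m$. By Lemma~\ref{lem:walk},
\begin{equation}\label{epsdef}
\eps:=\int_H|\langle f\circ h,f\rangle|^2\,\varpi(h)\,dh\ge c\gamma^C.
\end{equation}
In view of \eqref{gamma} and \eqref{epsdef}, the following lemma completes the proof of Theorem~\ref{thm:smoothing}.

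\begin{lemma}\label{lem:inverse}
$\norm f_*\ge c\eps^C$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:inverse}}

Assume that $\eps>0$. Call a quantity \emph{moderate} if its size is at most $C\eps^{-C}$, with $C$ independent of $f$. The elements of $\fh$ that occur below range over fixed bounded sets. They act as skew-symmetric operators on test functions.

The operator
\[
A=\int_H\Pi_{f\circ h}\,\varpi(h)\,dh
\]
is nonnegative, has trace $1$, and satisfies $\langle Af,f\rangle=\eps$. Its kernel is smooth and is supported in a fixed compact set. The same is therefore true of its eigenfunctions with nonzero eigenvalues. Conjugating $A$ by the flow of $V\in\fh$ amounts to translating $\varpi$ on the right. Differentiating, we find that
\begin{equation}\label{commA}
\norm{(VA-AV)\phi}_2\le C\norm\phi_2\qquad\text{for }\phi\in C_0^\infty(G).
\end{equation}

At most $2/\eps$ eigenvalues of $A$ are as large as $\eps/2$. So $[\eps/2,\eps]$ contains an open interval of length $\eps^2/6$ that is free of eigenvalues. Let $\Pi$ be the spectral projection for the eigenvalues above this interval. Its rank lies between $1$ and $2/\eps$. If $\phi$ is in its range and $A\phi=\lambda\phi$, then $(\lambda-A)V\phi=(VA-AV)\phi$. On the range of $I-\Pi$ we have $\lambda-A\ge\eps^2/6$. Hence by \eqref{commA},
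\begin{equation}\label{offdiag}
\norm{(I-\Pi)V\Pi}\ \text{ is moderate for }V\in\fh.
\end{equation}

Let $V_\Pi=\Pi V\Pi$, a skew-Hermitian matrix acting on the range of $\Pi$. For $\phi,\phi'$ in that range,
\[
\langle VW\phi,\phi'\rangle-\langle V_\Pi W_\Pi\phi,\phi'\rangle=-\langle(I-\Pi)W\phi,(I-\Pi)V\phi'\rangle.
\]
Therefore
\begin{equation}\label{defect}
\norm{[V_\Pi,W_\Pi]-[V,W]_\Pi}\ \text{ is moderate for }V,W\in\fh.
\end{equation}

The matrices $V_\Pi$ themselves may be arbitrarily large. We claim, however, that $X_\Pi$ is moderate for $X\in\fh'$. Let $\fh_1=\fh$ and $\fh_{i+1}=[\fh,\fh_i]$. We argue by descending induction on $i\ge2$, starting from a value with $\fh_{i+1}=0$. It suffices to treat $X=[V,W]$ with $V\in\fh$ and $W\in\fh_{i-1}$. Then $[V,X]$ and $[W,X]$ lie in $\fh_{i+1}$. By the induction hypothesis and \eqref{defect}, both $[V_\Pi,X_\Pi]$ and $[W_\Pi,X_\Pi]$ are moderate.

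Let $b=\norm{X_\Pi}$, and suppose that $b\ge1$. For one choice of sign, the Hermitian matrix $\pm\sqrt{-1}\,X_\Pi$ has $b$ as an eigenvalue. It has at most $2/\eps$ eigenvalues, so its spectrum has a gap of length at least $\eps/4$ within $[b/2,b]$. Let $E$ be its spectral projection above this gap, and let $E'=\Pi-E$.

In an eigenbasis of $X_\Pi$, each entry of $[V_\Pi,X_\Pi]$ is the corresponding entry of $V_\Pi$ multiplied by a difference of eigenvalues. So the blocks $EV_\Pi E'$ and $E'V_\Pi E$ are moderate, and likewise for $W$. The diagonal blocks cancel in the trace of the commutator:
\[
\tr\big(E[V_\Pi,W_\Pi]\big)=\tr\big(EV_\Pi E'W_\Pi E-EW_\Pi E'V_\Pi E\big).
\]
This trace is thus moderate, and by \eqref{defect} so is $\tr(EX_\Pi)$. But $|\tr(EX_\Pi)|\ge b/2$. The claim is proved.

Let $\phi$ be a unit eigenfunction for the largest eigenvalue of $A$. By the claim and \eqref{offdiag}, $\norm{X\phi}_2$ is moderate for $X\in\fh'$. Since
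\[
\int_H|\langle f\circ h,\phi\rangle|^2\varpi(h)\,dh=\langle A\phi,\phi\rangle\ge\eps,
\]
there is an $h$ in the support of $\varpi$ for which $\phi'=\phi\circ h^{-1}$ satisfies $|\langle f,\phi'\rangle|\ge\eps^{1/2}$. Conjugation by $h$ preserves $\fh'$, so $\norm{X\phi'}_2$ is also moderate for $X\in\fh'$. The support of $\phi'$ lies in a fixed compact set. By Lemma~\ref{lem:span}, each $\norm{Z_\nu\phi'}_2$ is therefore moderate. Testing $f$ against $\phi'$ gives $\norm f_*\ge c\eps^C$. \qed

\end{document}
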